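\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\BS}{\mathfrak S}\newcommand{\lam}{\lambda}
\newcommand{\ft}{\mathfrak t}\newcommand{\fs}{\mathfrak s}
\newcommand{\B}{\mathcal B}\newcommand{\Y}{\mathcal Y}\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\Std}{Std}\DeclareMathOperator{\res}{res}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Specht filtrations and designs]{Specht filtrations and designs of permutations and perfect matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\lam$ be a partition of $n$ and let $t=n-\lam_1$. We study $\lam$-transitive sets of permutations and $\lam$-factorisations of $K_{2n}$. Using integral Specht filtrations, we find the exact divisibility condition on the size of such a design. We show that it is sufficient whenever the design and its complement are to have at least $(2n)^{ct}$ elements, and we count the designs asymptotically. We also construct designs by a deterministic algorithm. In particular, for all $n$ and $t$, an exactly $t$-wise uniform set of $n^{O(t)}$ permutations can be constructed in time $n^{O(t)}$.
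\end{abstract}
\maketitle

\section{Introduction}

Let $n\ge2$. Let $\Gamma$ be one of the following graphs on $\{1,\dots,2n\}$, with the indicated group $G$ of automorphisms.
\begin{enumerate}
\item[(I)] $\Gamma=K_{2n}$ and $G=\BS_{2n}$.
\item[(II)] $\Gamma=K_{n,n}$, whose two sides are the odd and the even vertices, and $G=\BS_n\times\BS_n$.
\end{enumerate}
Let $\Omega$ be the set of perfect matchings of $\Gamma$. It is the set of Brauer $n$-diagrams in case (I), and is identified with $\BS_n$ in case (II). The group $G$ acts transitively on $\Omega$ from the right, and we denote this action by $\ast$. We regard elements of $\Q\Omega$ also as functions on $\Omega$, and use the inner product for which $\Omega$ is orthonormal. The sum of all elements of $\Omega$ is denoted by $\one$.

Let $\lam\vdash n$. Cut the sequence $1,\dots,2n$ into intervals of lengths $2\lam_1,2\lam_2,\dots$. An image $\Pi$ of this set partition under $G$ is called a \emph{splitting of type $\lam$}. Let $X_\Pi$ be the sum of all $M\in\Omega$ each of whose edges lies inside a block of $\Pi$. We write $X_\lam$ for the element belonging to the intervals themselves. The number of terms of $X_\Pi$ is
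$$\xi_\lam=\prod_i(2\lam_i-1)!!\quad\text{in case (I)},\qquad \xi_\lam=\prod_i\lam_i!\quad\text{in case (II)}.$$

An element $y\in\Z\Omega$ is a \emph{signed $\lam$-design} if $\langle y,X_\Pi\rangle$ is the same for all splittings $\Pi$ of type $\lam$. Its \emph{size} is $N=\langle y,\one\rangle$. By double counting, the common value, called the \emph{index}, is $N\xi_\lam/|\Omega|$. We call $y$ a \emph{$\lam$-design} if its coefficients are nonnegative, and a \emph{simple} one if they lie in $\{0,1\}$. For $1\le t<n$, an $(n-t,1^t)$-design is called a \emph{$t$-design}. This means that any $t$ disjoint edges of $\Gamma$ lie in the same number of its members.

In case (II), simple $\lam$-designs are the $\lam$-transitive sets of Martin and Sagan \cite{MS}, and $t$-designs are the \emph{$t$-wise uniform}, or $t$-wise independent, families of permutations. In case (I), $1$-designs of index one are $1$-factorisations, and $2$-designs are hyperfactorisations. These and the higher $t$-designs go back to Cameron \cite{Ca}, and nontrivial hyperfactorisations were constructed in \cite{BJV}. General $\lam$ was introduced by Bamberg and Klawuhn \cite{BK}. It is shown in \cite{MS} and \cite{BK} that a $\lam$-design is a $\mu$-design for every $\mu\unrhd\lam$, which imposes divisibility conditions on its size.

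For $t\le3$ and suitable $n$, affine and projective groups are small $t$-wise uniform families. For $t\ge4$ and $n\ge25$, the only $t$-transitive groups are the symmetric and alternating groups. Kaplan, Naor and Reingold \cite{KNR} constructed small families that are approximately uniform. Alon and Lovett \cite{AL} obtained exactly uniform distributions on $n^{O(t)}$ permutations, but with unequal weights. The explicit families of Finucane, Peled and Yaari \cite{FPY} are exact, but have size exponential in $n$. Kuperberg, Lovett and Peled proved nonconstructively that $t$-wise uniform sets of size $n^{O(t)}$ exist. We shall use the following weak form of their general theorem.

\begin{lem}[{\cite[Theorems 2.4 and 2.5]{KLP}}]\label{klp}
There is an absolute constant $C$ with the following property. Let a group act transitively on a finite set $\Omega$, and let $V\subseteq\Q\Omega$ be a stable subspace of dimension $D$ containing $\one$. Suppose that $V$ is spanned by $0$--$1$ vectors, and that $V^\perp$ is spanned by integer vectors of $\ell_1$-norm at most $b$, where $b\ge1$. Let $N$ be an integer, and put $\theta=N/|\Omega|$ and $N^*=\min(N,|\Omega|-N)$. If $N^*\ge(2bD)^C$ and $\theta\one+V^\perp$ contains an integer vector, then the number of $0$--$1$ vectors in $\theta\one+V^\perp$ is
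\begin{equation}\label{count}
\frac{1+\delta}{\theta^N(1-\theta)^{|\Omega|-N}\bigl(2\pi\theta(1-\theta)\bigr)^{D/2}\sqrt\Delta},\qquad|\delta|\le(N^*)^{-1/4},
\end{equation}
where $\Delta$ is the Gram determinant of the lattice $V\cap\Z\Omega$.
\end{lem}

This leaves two problems. The first is to decide which sizes occur and how many designs there are, which requires knowledge of the lattice $V\cap\Z\Omega$. The second is to construct small designs efficiently. For permutations both are left open in \cite{KLP}, and to our knowledge no construction of $t$-wise uniform families of polynomial size was known for any $t\ge4$. In this paper we solve the first problem throughout the range of Lemma \ref{klp}, and we solve the second, in both cases and for every $\lam$.

The starting point is an idea of Hu \cite{Hu}. He showed that suitable translates of the sums $X_\mu$ form an integral basis of the Brauer algebra, adapted to a Specht filtration for $\BS_{2n}$. He used this to describe the annihilator of symplectic tensor space in every characteristic. These same sums are the linear forms that define a design. Indeed, the lattice governing $t$-designs in case (I) is the annihilator for a symplectic space of dimension $2(n-t-1)$. Hu's basis therefore solves the design equations over $\Z$, and the layers of his filtration compute $\Delta$. In case (II) the basis of Murphy \cite{Mu} plays the same role. For related integral results see \cite{Pa} and \cite{BDM}. Solving design equations over $\Z$ first is the method of Graver--Jurkat \cite{GJ} and Wilson \cite{Wi}.

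The sizes and the numbers of designs are given in Theorems \ref{signed}, \ref{gram} and \ref{exist}. The constructions are Theorems \ref{multi} and \ref{simple}. We do not optimise the constants in the exponents, and our results say nothing about the existence of designs of index one. Our algorithms list a whole design in time polynomial in its size. It would be interesting to evaluate a single member in time polynomial in $t$ and $\log n$.

\section{The $G$-action on $\Z\Omega$}

In this section we describe the lattice attached to $\lam$-designs. We then determine the sizes of signed designs and the Gram determinant of the lattice.

Let $S^\nu$ be the rational Specht module of a partition $\nu$, and let $f^\nu=\dim S^\nu$. For $\mu\vdash n$, put $S_\mu=S^{2\mu}$ in case (I) and $S_\mu=S^\mu\boxtimes S^\mu$ in case (II). Then
$$\Q\Omega=\bigoplus_{\mu\vdash n}S_\mu;$$
see \cite[VII.2]{Mac} for case (I). The summands are absolutely irreducible and pairwise non-isomorphic, hence orthogonal. Let $\pr_\mu$ be the projection onto $S_\mu$. Let $V_\lam$ be the span of the $X_\Pi$ of type $\lam$, which is the submodule generated by $X_\lam$. It contains $\one$, and $y\in\Z\Omega$ is a signed $\lam$-design of size $N$ if and only if
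\begin{equation}\label{design}
y-\frac N{|\Omega|}\one\in V_\lam^\perp .
\end{equation}

For a node $s$ of $\mu$, let $a(s)$ and $l(s)$ be its arm and leg lengths. We define
$$\kappa_\mu=\frac{\prod_i(2\mu_i)!}{\prod_s(2a(s)+l(s)+2)}\ \text{ in case (I)},\qquad
\kappa_\mu=\frac{\prod_i(\mu_i!)^2}{\prod_s(a(s)+l(s)+1)}\ \text{ in case (II)}.$$
The first assertion below is known \cite{MS,BK}. We prove it together with the second.

\begin{lem}\label{rational}
We have $V_\lam=\bigoplus_{\mu\unrhd\lam}S_\mu$ and $\|\pr_\mu X_\mu\|^2=\kappa_\mu$.
\end{lem}

\begin{proof}
For the first assertion we must show that $\pr_\mu X_\lam\ne0$ exactly when $\mu\unrhd\lam$. In case (II), $X_\lam$ is the sum of the Young subgroup $\BS_\lam$. Hence
$$\|\pr_\mu X_\lam\|^2=\frac{f^\mu}{n!}\sum_{u,w\in\BS_\lam}\chi^\mu(u^{-1}w)=\frac{f^\mu}{n!}\,\xi_\lam^2K_{\mu\lam},$$
where $K_{\mu\lam}$ is the Kostka number. Both assertions follow, the second by the hook formula.

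In case (I) we use the following facts from \cite[VI.10, VII.2]{Mac}. The matrix entries of $\pr_\mu$ are $f^{2\mu}\omega^\mu(M',M)/|\Omega|$, where $\omega^\mu$ is the zonal spherical function. For fixed $M'$, the zonal polynomial is
$$Z_\mu=\sum_{M\in\Omega}\omega^\mu(M',M)\,p_{\alpha(M',M)},$$
where $\alpha(M',M)$ lists the half-lengths of the cycles of $M'\cup M$. The coefficient $z_{\mu\lam}$ of $x^\lam$ in $Z_\mu$ is positive if $\mu\unrhd\lam$ and zero otherwise. Finally, $z_{\mu\mu}=\prod_s(2a(s)+l(s)+1)$.

The coefficient of $x^\lam$ in $p_{\alpha(M',M)}$ counts the colourings of the edges of $M'$, with $\lam_i$ edges of colour $i$, for which every edge of $M$ joins vertices of equal colour. There are $n!/\prod_i\lam_i!$ colourings in all, and the stabiliser of $M'$ permutes them transitively. Thus, if $M'$ occurs in $X_\lam$, the sum of $\omega^\mu(M',M)$ over the terms $M$ of $X_\lam$ is $z_{\mu\lam}\prod_i\lam_i!/n!$. Summing over $M'$ gives
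$$\|\pr_\mu X_\lam\|^2=\xi_\lam\,\frac{f^{2\mu}}{|\Omega|}\,\frac{\prod_i\lam_i!}{n!}\,z_{\mu\lam}.$$
This proves the first assertion. The hook lengths of $2\mu$ are the numbers $2a(s)+l(s)+1$ and $2a(s)+l(s)+2$, and $|\Omega|=(2n)!/(2^nn!)$. Substituting these gives the second.
\end{proof}

Let $\Std(\nu)$ be the set of standard $\nu$-tableaux. Let $\ft^\nu$ be the tableau filled in order along rows, and define $d(\ft)$ by $\ft^\nu d(\ft)=\ft$. Put
$$\mathcal X_\mu=\begin{cases}\{X_\mu\ast d(\ft)\mid\ft\in\Std(2\mu)\}&\text{in case (I)},\\
\{X_\mu\ast(d(\fs),d(\ft))\mid\fs,\ft\in\Std(\mu)\}&\text{in case (II)}.\end{cases}$$

\begin{lem}[{\cite[Theorem 2.12]{Hu}, \cite{Mu}}]\label{basis}
The elements listed in the sets $\mathcal X_\mu$, for $\mu\vdash n$, form a $\Z$-basis of $\Z\Omega$.
\end{lem}

Since $|\mathcal X_\mu|=\dim S_\mu$ and $\mathcal X_\mu\subseteq V_\mu$, Lemma \ref{rational} shows that $\bigcup_{\mu\unrhd\lam}\mathcal X_\mu$ is a $\Q$-basis of $V_\lam$. By Lemma \ref{basis} it is also a $\Z$-basis of
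$$\mathcal M^\lam:=V_\lam\cap\Z\Omega .$$
In case (I), this is the term of Hu's filtration indexed by $2\lam$.

\begin{thm}\label{signed}
A signed $\lam$-design of size $N$ exists if and only if $N$ is a multiple of
$$N_\lam:=\frac{|\Omega|}{\gcd\{\xi_\mu\mid\mu\unrhd\lam\}}.$$
\end{thm}

\begin{proof}
Condition \eqref{design} says that $\langle y,X\rangle=N\xi_\mu/|\Omega|$ for all $\mu\unrhd\lam$ and all $X\in\mathcal X_\mu$. The inner product on $\Z\Omega$ is unimodular. So, by Lemma \ref{basis}, any integers can be prescribed as the inner products of some $y\in\Z\Omega$ with the basis elements. Hence $y$ exists exactly when all the numbers $N\xi_\mu/|\Omega|$ are integers. The greatest common divisor divides $\xi_{(n)}=|\Omega|$, so this is the stated condition.
\end{proof}

\begin{cor}\label{hook}
For $\lam=(n-t,1^t)$, the number $N_\lam$ is $(2n-1)(2n-3)\cdots(2n-2t+1)$ in case (I), and $n(n-1)\cdots(n-t+1)$ in case (II). Thus signed $t$-designs of every index exist.
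\end{cor}

\begin{proof}
If $\mu\unrhd\lam$, then $\mu_1\ge n-t$, so $\xi_\lam$ divides $\xi_\mu$.
\end{proof}

\begin{rem}
For other $\lam$ the index can be restricted. In case (I), with $n\ge4$ and $\lam=(n-2,2)$, the greatest common divisor is $(2n-5)!!\gcd(3,n)$. The possible indices of signed designs are then the multiples of $3/\gcd(3,n)$. For $n=4$ this reflects the phenomenon in \cite[Remark 2.13]{Hu}: the element $X_\lam$ need not generate $\mathcal M^\lam$ over $\Z G$.
\end{rem}

For a node $A=(i,j)$ put $\res A=j-i$. An \emph{inversion} of $\ft\in\Std(\nu)$ is a pair of nodes $(A,B)$ such that $A$ lies in a higher row than $B$ and $\ft(A)>\ft(B)$. We define
$$\gamma_\ft=\prod_{\text{inversions }(A,B)}\Bigl(1-\frac1{(\res A-\res B)^2}\Bigr),\qquad g_\nu=\prod_{\ft\in\Std(\nu)}\gamma_\ft .$$
Up to normalisation, $g_\nu$ is the Gram determinant of a Specht module; compare \cite{JM}.

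\begin{thm}\label{gram}
The Gram determinant of $\mathcal M^\lam$ is
$$\Delta_\lam=\prod_{\mu\unrhd\lam}\kappa_\mu^{\,f^{2\mu}}g_{2\mu}\ \text{ in case (I)},\qquad
\Delta_\lam=\prod_{\mu\unrhd\lam}\kappa_\mu^{\,(f^\mu)^2}g_\mu^{\,2f^\mu}\ \text{ in case (II)}.$$
\end{thm}

\begin{proof}
If $X\in\mathcal X_\mu$, then $X-\pr_\mu X$ lies in $\bigoplus_{\nu\rhd\mu}S_\nu$, which is spanned by the sets $\mathcal X_\nu$ with $\nu\rhd\mu$. Replacing each $X$ by $\pr_\mu X$ is therefore a unitriangular change of basis. So $\Delta_\lam$ is the product, over $\mu\unrhd\lam$, of the Gram determinants of the families $\pr_\mu\mathcal X_\mu$.

Let $\{u_\ft\}$ be Young's orthonormal basis of $\mathbb R\otimes S^\nu$. The line fixed by $\BS_\nu$ is spanned by $u=u_{\ft^\nu}$. We claim that $u\,d(\ft)$ equals $\sqrt{\gamma_\ft}\,u_\ft$ plus a combination of vectors $u_\fs$ for which $\fs$ has fewer inversions than $\ft$. If $\ft\ne\ft^\nu$, choose $i$ such that $i+1$ lies in a higher row of $\ft$ than $i$, and let $s_i=(i,i+1)$. Then $\ft s_i$ is standard, and its inversions are those of $\ft$ except the pair containing $i+1$ and $i$. The claim now follows by induction from Young's formula
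$$u_\fs s_i=h^{-1}u_\fs+\sqrt{1-h^{-2}}\,u_{\fs s_i},$$
where $h$ is the difference of the residues of $i+1$ and $i$ in $\fs$. Consequently the vectors $u\,d(\ft)$ have Gram determinant $g_\nu$.

The vector $\pr_\mu X_\mu$ is fixed by $\BS_{2\mu}$ in case (I) and by $\BS_\mu\times\BS_\mu$ in case (II). By Lemma \ref{rational} it equals $\pm\sqrt{\kappa_\mu}\,u$, respectively $\pm\sqrt{\kappa_\mu}\,u\otimes u$. This gives the two formulas.
\end{proof}

For example, take $n=3$ and $\lam=(1^3)$ in case (I). The three factors are $15$, $(12/5)^9\cdot5^8/6^9$ and $3^{-5}\cdot81/512$. Their product is $1$, as it must be, because $\mathcal M^\lam=\Z\Omega$.

\section{Existence and enumeration of simple designs}

In this section we find short vectors spanning $V_\lam^\perp$, and combine them with the results of Section 2. From now on $\lam\ne(n)$ and $t:=n-\lam_1$. A splitting of type $\lam$ is determined by listing the $2t$ vertices outside a largest block. So there are at most $(2n)^{2t}$ of them, and $\dim V_\lam\le(2n)^{2t}$.

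For $\mu\vdash n$, let $Y_\mu\in\Z G$ be the signed sum of the column stabiliser of a tableau. In case (I) we take a $2\mu$-tableau filled with all the vertices. In case (II) we take a $\mu$-tableau filled with the odd vertices. Put
$$\Lambda=\{\mu\vdash n\mid\mu\ntrianglerighteq\lam,\ \mu_1\ge n-t-1\},$$
and let $\Y$ be the set of all $G$-conjugates of the elements $Y_\mu$ with $\mu\in\Lambda$.

For $\mu\in\Lambda$, the columns of length at least two contain at most $4(t+1)\le8t$ vertices. Hence each $Y\in\Y$ moves at most $8t$ vertices and has at most $(2n)^{8t}$ terms. Since $|\Lambda|\le2^{t+1}$, we also have $|\Y|\le(2n)^{10t}$. Antisymmetrisers are used for the same purpose, for $t$-wise uniform permutations, in \cite{KLP}.

\begin{lem}\label{short}
The space $V_\lam^\perp$ is spanned by the vectors $M\ast Y$ with $M\in\Omega$ and $Y\in\Y$.
\end{lem}

\begin{proof}
By Young's rule twisted by the sign character, $S_\nu\ast Y_\mu\ne0$ if and only if $\nu\unlhd\mu$. So the vectors in question span the sum of those $S_\nu$ for which $\nu\unlhd\mu$ for some $\mu\in\Lambda$. Every such $\nu$ satisfies $\nu\ntrianglerighteq\lam$.

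Conversely, let $\nu\ntrianglerighteq\lam$. If $\nu_1\ge n-t-1$, then $\nu\in\Lambda$. Otherwise, move nodes from the last row of $\nu$ to the first until the first row has length $n-t-1<\lam_1$. The result dominates $\nu$ and lies in $\Lambda$. Now apply Lemma \ref{rational}.
\end{proof}

\begin{thm}\label{exist}
There is an absolute constant $c$ such that the following holds in both cases, for every $n$ and every $\lam\ne(n)$. Suppose that
$$(2n)^{ct}\le N\le|\Omega|-(2n)^{ct}.$$
Then a simple $\lam$-design of size $N$ exists if and only if $N_\lam$ divides $N$. When it does, the number of these designs is given by \eqref{count}, with $D=\sum_{\mu\unrhd\lam}\dim S_\mu$ and with $\Delta=\Delta_\lam$ as in Theorem \ref{gram}.
\end{thm}

\begin{proof}
Necessity follows from Theorem \ref{signed}. For the rest, apply Lemma \ref{klp} to $V=V_\lam$. This space is $G$-stable, contains $\one$, and is spanned by the $0$--$1$ vectors $X_\Pi$. We have $D\le(2n)^{2t}$, and Lemma \ref{short} allows $b=(2n)^{8t}$. Theorem \ref{signed} supplies the required integer vector. Since $|\delta|<1$, the number \eqref{count} is positive.
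\end{proof}

\begin{cor}
In the range of Theorem \ref{exist}, the sizes of $t$-wise uniform subsets of $\BS_n$ are exactly the multiples of $n(n-1)\cdots(n-t+1)$. The sizes of simple $t$-designs in $K_{2n}$ are exactly the multiples of $(2n-1)(2n-3)\cdots(2n-2t+1)$.
\end{cor}

\begin{proof}
Combine Theorem \ref{exist} with Corollary \ref{hook}.
\end{proof}

\section{The construction of designs}

In this section we construct designs without using Lemma \ref{klp}. We first find a fractional design of small support. We then round it, repairing the error with matchings close to a fixed one. Theorem \ref{signed} guarantees that the repair is possible.

All constants implied by $O(\cdot)$ are absolute. We use three standard polynomial-time algorithms \cite{Sch}: for solving linear systems over $\Q$, for solving them over $\Z$, and for finding a basic feasible solution of a linear program.

For a set $P$ of disjoint edges of $\Gamma$, let $X_P$ be the sum of the $M\in\Omega$ containing $P$. Put $W=V_{(n-t,1^t)}$. This space is spanned by the $X_P$ with $|P|\le t$, and it contains $V_\lam$. Let
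$$M_0=\bigl\{\{2i-1,2i\}\mid1\le i\le n\bigr\},\qquad \B_j=\{M\in\Omega\mid|M_0\setminus M|\le j\}.$$
There are at most $(2n)^{2j}$ sets of at most $j$ edges. Since $M$ is determined by $M\setminus M_0$, we have $|\B_j|\le(2n)^{2j}$. If $M\in\B_j$ and $Y\in\Y$, then $M\ast Y\in\Z\B_{j+8t}$.

\begin{lem}\label{reduce}
There is a linear map $\rho:\Z\Omega\to\Z\B_{8t}$ such that, for each $M\in\Omega$,
$$M-\rho(M)\in W^\perp\quad\text{and}\quad\|\rho(M)\|_1\le(4n+1)^{4t}.$$
The vector $\rho(M)$ can be computed in time $(2n)^{O(t)}$.
\end{lem}

\begin{proof}
Write $M=M_0\ast g$, where in case (II) the element $g$ moves only even vertices. Every cycle is a product of two reflections. So $g=\sigma\tau$, where each of $\sigma$ and $\tau$ is a product of disjoint transpositions in $G$. Number all these transpositions $1,\dots,m$, so that $m\le2n$. For $S\subseteq\{1,\dots,m\}$, let $g_S$ be the product obtained by keeping only the transpositions in $S$, and put $M_S=M_0\ast g_S$.

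The preimage of a vertex under $g_S$ is found by two successive questions of the form ``is $i\in S$?''. Whether a given edge lies in $M_S$ is therefore decided by four such questions. Hence, for $f\in W$, the function $S\mapsto f(M_S)$ is a polynomial of degree at most $4t$ in the indicator variables of $S$. Its coefficient at the squarefree monomial indexed by $T$ is $\sum_{S\subseteq T}(-1)^{|T\setminus S|}f(M_S)$, and $f(M)$ is the sum of all its coefficients. We may thus take
$$\rho(M)=\sum_{|T|\le4t}\ \sum_{S\subseteq T}(-1)^{|T\setminus S|}M_S .$$
Each $g_S$ occurring here moves at most $8t$ vertices, so $M_S\in\B_{8t}$. The number of terms is $\sum_{j\le4t}\binom mj2^j\le(2m+1)^{4t}$.
\end{proof}

We extend $\rho$ linearly to $\Q\Omega$. The spanning set in Lemma \ref{short} is too large to list, so we need a local form of that lemma.

\begin{lem}\label{local}
Every element of $V_\lam^\perp\cap\Q\B_{8t}$ is a rational combination of vectors $M\ast Y$ with $M\in\B_{32t}$ and $Y\in\Y$.
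\end{lem}

We postpone the proof to Section 5. The first step in the next proof is the method of Koller and Megiddo \cite{KM}. Weighted designs of small support are also constructed in \cite{AL}.

\begin{lem}\label{frac}
In time $(2n)^{O(t)}$ one can compute a vector $x\in\Q\Omega$, with nonnegative coefficients and support of size $(2n)^{O(t)}$, such that
$$x-\frac1{|\Omega|}\one\in W^\perp\quad\text{and}\quad x(M)\ge\varepsilon:=(2n)^{-82t}\ \text{ for all }M\in\B_{40t}.$$
\end{lem}

\begin{proof}
Let $\overline X_Q$ be $X_Q$ divided by its number of terms. Each $\langle\overline X_Q,X_P\rangle$ is zero or an explicit quotient of factorials or double factorials. For a family $\mathcal Q$ of sets of $j$ disjoint edges, consider the linear program
$$\sum_{Q\in\mathcal Q}\nu(Q)\langle\overline X_Q,X_P\rangle=\langle\overline X_\emptyset,X_P\rangle\quad(|P|\le2t),\qquad\nu\ge0 .$$
It is feasible for $\mathcal Q=\{\emptyset\}$. If $j<n$, then $\overline X_Q$ is the average of the $\overline X_{Q\cup\{e\}}$, where $e$ runs over the edges joining the least vertex not covered by $Q$ to another uncovered vertex. So the program remains feasible when every $Q$ is replaced by these extensions. We compute a basic feasible solution and keep only its support, which has at most $(2n)^{4t}$ members. The right-hand side never changes, so all numbers have size polynomial in $(2n)^t$.

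After $n$ steps we obtain a probability distribution $\nu$ on $\Omega$, supported on at most $(2n)^{4t}$ matchings. It agrees with the uniform distribution on every $X_P$ with $|P|\le2t$. In particular, it does so on the pointwise product of any two elements of $W$.

Let $k(M',M)$ be $|\Omega|$ times the $(M',M)$ entry of the orthogonal projection onto $W$. By transitivity, $k(M,M)=\dim W$. The Cauchy--Schwarz inequality gives $|k(M',M)|\le\dim W\le(2n)^{2t}$. Since $k(M',\cdot)\in W$, we have for all $f\in W$
$$\sum_M\nu(M)k(M',M)f(M)=\frac1{|\Omega|}\sum_Mk(M',M)f(M)=f(M').$$
It follows that
$$x=\varepsilon\sum_{M'\in\B_{40t}}M'+\sum_M\nu(M)\Bigl(1-\varepsilon\sum_{M'\in\B_{40t}}k(M',M)\Bigr)M$$
has the same inner products with $W$ as $\nu$. The expressions in parentheses are nonnegative, because $|\B_{40t}|\le(2n)^{80t}$. So a vector with the required properties is supported on the union of $\B_{40t}$ and the support of $\nu$. One more linear program finds such a vector.
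\end{proof}

\begin{thm}\label{multi}
There are an absolute constant $c$ and a deterministic algorithm with the following property. Given $\lam\ne(n)$ and a multiple $N\ge(2n)^{ct}$ of $N_\lam$, the algorithm outputs a $\lam$-design of size $N$, as a list of matchings with multiplicities. Its running time is polynomial in $(2n)^t$ and $\log N$.
\end{thm}

\begin{proof}
In this proof $\equiv$ denotes congruence modulo $V_\lam^\perp$, which contains $W^\perp$. Compute $x$ as in Lemma \ref{frac}. Let $u$ be obtained from $Nx$ by rounding each coefficient down, and put $a=\rho(Nx-u)$. Then
$$a\in\Q\B_{8t},\qquad u+a\equiv Nx,\qquad\|a\|_1\le(2n)^{O(t)}.$$

By Theorem \ref{signed} there is $z_0\in\Z\Omega$ with $z_0\equiv Nx$. The integer vector $\rho(z_0-u)$ is then congruent to $a$. Hence the system
$$\langle z,X_\Pi\rangle=\langle a,X_\Pi\rangle\qquad(\Pi\text{ of type }\lam)$$
has a solution $z\in\Z\B_{8t}$. It has $(2n)^{O(t)}$ equations and unknowns, so we can compute a solution $z$. The coefficients of $z$ may be large, and we now reduce them.

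List the vectors of Lemma \ref{local} as $k_1,\dots,k_r$. They lie in $V_\lam^\perp\cap\Z\B_{40t}$, their $\ell_1$-norms are at most $(2n)^{8t}$, and $r\le(2n)^{74t}$. By that lemma we can compute rational numbers $c_i$ with $a-z=\sum_ic_ik_i$. Put
$$y=u+z+\sum_i\lfloor c_i\rfloor k_i=u+a-\sum_i\bigl(c_i-\lfloor c_i\rfloor\bigr)k_i .$$
The first expression shows that $y\in\Z\Omega$. The second shows that $y\equiv Nx$, so $y$ is a signed $\lam$-design of size $N$. It also shows that $y-u$ is supported on $\B_{40t}$, and that $\|y-u\|_1\le(2n)^{O(t)}$ independently of $N$.

Now $u\ge0$ everywhere, and $u(M)\ge\varepsilon N-1$ on $\B_{40t}$. So $y\ge0$ if $c$ is large enough.
\end{proof}

We finally remove repetitions. By Lemma \ref{rational}, a $t$-design is a $\lam$-design for every $\lam$ with $\lam_1\ge n-t$, so it suffices to treat $t$-designs.

\begin{thm}\label{simple}
In both cases, for all $1\le t<n$, a simple $t$-design with between $1$ and $(2n)^{O(t)}$ members can be constructed deterministically in time $(2n)^{O(t)}$.
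\end{thm}

\begin{proof}
We use Theorem \ref{multi} in case (II) to list $g_1,\dots,g_N\in G$ as follows. In case (II) they form a $t$-wise uniform family of permutations of the even vertices. In case (I) they form a $2t$-wise uniform family of permutations of all $2n$ vertices. Then $\sum_iM\ast g_i$ is a $t$-design for every $M\in\Omega$. By Corollary \ref{hook} we can arrange that
$$1\le N\le2^m,\qquad m:=\lceil c_1t\log_2(2n)\rceil,$$
where $c_1\ge100$ is an absolute constant.

Let $c_2$ be a constant that is large compared with $c_1$. If $n\le c_2t$, we output $\Omega$ itself. Otherwise define $\ell$ by $2^\ell\le n<2^{\ell+1}$, and put
$$w=\min(3m,2^{\ell-1}),\qquad L=\lceil3m/w\rceil .$$
Then $3m\le wL\le6m$. Since $c_2$ is large, we also have $w\ge100t$ and $L\le\ell$.

Label $2^\ell$ of the even vertices by the elements of $\F_2^\ell$. For $1\le j\le L$, choose $w$ of the $2^{\ell-1}$ disjoint transpositions $(v,v+e_j)$, and let $A_j\cong\F_2^w$ be the group they generate. Suppose that $h=h_1\cdots h_L$ with $h_j\in A_j$. The $j$th coordinates of $v$ and $vh$ differ exactly when $h_j$ moves $vh_1\cdots h_{j-1}$. So $h$ determines $h_1,\dots,h_L$ in turn. The $2^{wL}$ matchings $M_0\ast h$ are therefore distinct.

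Put $d=\lfloor w/4\rfloor$. We can choose greedily $w$ vectors of $\F_2^d$, any $t$ of which are linearly independent, because
$$\sum_{j<t}\binom wj\le(ew/t)^t\le2^{w/10}<2^d .$$
This is the Gilbert--Varshamov argument. Regarded as linear forms, these vectors map $\F_2^d$ onto a subspace of $\F_2^w$ that projects onto any $t$ coordinates. Let $C_j\subseteq A_j$ be the corresponding subgroup. For $a=(a_1,\dots,a_L)\in A_1\times\dots\times A_L$, put
$$\beta(a)=\sum_{h_1\in a_1C_1}\cdots\sum_{h_L\in a_LC_L}M_0\ast(h_1\cdots h_L).$$
This is a sum of $J:=|C_1|^L\le2^{wL/4}$ distinct matchings.

The image of a $t$-tuple of vertices under $h_j\in A_j$ depends on at most $t$ coordinates of $h_j$. These coordinates are uniformly distributed on every coset of $C_j$. So the distribution of the image of a $t$-tuple under $h_1\cdots h_L$ does not depend on $a$. Hence the class of $\beta(a)$ modulo $W^\perp$ does not depend on $a$. As $W^\perp$ is $G$-stable, every sum
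$$y=\sum_{i=1}^N\beta(a^{(i)})\ast g_i$$
is congruent modulo $W^\perp$ to $\sum_i\beta(1)\ast g_i$. Therefore $y$ is a $t$-design.

We choose $a^{(1)},a^{(2)},\dots$ in turn so that the summands have disjoint supports. If $a^{(i)}$ is uniformly random, each of the $J$ terms of $\beta(a^{(i)})\ast g_i$ is uniform on a set of $2^{wL}$ matchings. The expected number of these terms that have already been used is thus at most
$$NJ^2\,2^{-wL}\le2^{m-wL/2}<1 .$$
So a suitable $a^{(i)}$ exists, and we find it by trying all $2^{wL}\le2^{6m}$ possibilities. The resulting design is simple and has $NJ\le2^{3m}$ members.
\end{proof}

\begin{rem}
Every nonzero $t$-design has size at least $n(n-1)\cdots(n-t+1)\ge n^{t/2}$. So the size and the running time in Theorem \ref{simple} are polynomial in the smallest possible size, uniformly in $n$ and $t$.
\end{rem}

\section{Proof of Lemma \ref{local}}

Put $q=16t$. Let $R$ be the span of the vectors $M\ast Y$ with $M\in\B_{2q}$ and $Y\in\Y$. If $n\le2q$, then $\B_{2q}=\Omega$ and the lemma is contained in Lemma \ref{short}. We therefore assume that $n>2q$. We first prove the corresponding statement for $W$. It is an elementary instance of the bounded generation of syzygies of FI-modules; compare \cite{CE}.

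\begin{lem}\label{fi}
We have $W^\perp\cap\Q\B_q\subseteq R$.
\end{lem}

\begin{proof}
Let $H\cong\BS_n$ be the subgroup of $G$ that permutes the edges of $M_0$ and preserves the parity of vertices. The sets $\B_j$ are $H$-stable and $\Y$ is closed under conjugation, so $R$ is $H$-stable.

Let $P$ be a set of disjoint edges, none in $M_0$. Its \emph{range} is the set of $i$ such that $P$ covers $2i-1$ or $2i$. The range of $M\in\Omega$ is that of $M\setminus M_0$. Let $E=\Q\B_q$, and let $F$ be the vector space with basis the sets $P$ as above with $|P|\le t$. All basis elements of $E$ and $F$ have ranges of size at most $q$. Define an $H$-homomorphism
$$\phi:E\to F,\qquad\phi(M)=\sum_{P\subseteq M\setminus M_0,\ |P|\le t}P .$$
For $\{v,v'\}\in M_0$, the indicator function of this edge is $1$ minus the sum of the indicator functions of the other edges at $v$. Hence $W$ is spanned by the $X_P$ with $P$ a basis element of $F$. So the kernel $K$ of $\phi$ is $W^\perp\cap\Q\B_q$.

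Let $H'$ and $H''$ be the symmetric groups on $\{q+1,\dots,n\}$ and $\{q+1,\dots,2q\}$, regarded as subgroups of $H$. Every $H$-orbit in $\B_q$ contains a matching with range in $\{1,\dots,q\}$. So $E$ is generated by its $H'$-fixed vectors. By semisimplicity $K$ is a quotient of $E$, so the same is true of $K$. It therefore suffices to show that $K^{H'}\subseteq R$.

Let $E_0$ and $F_0$ be spanned by the basis elements with range in $\{1,\dots,2q\}$. Then $\phi(E_0)\subseteq F_0$. Every $H'$-orbit of basis elements contains one with range in $\{1,\dots,2q\}$, because ranges have size at most $q$. Any two such elements of one orbit are conjugate under $H''$, because the image of a basis element under $h\in H$ depends only on the restriction of $h$ to its range. Comparing orbit sums, we see that averaging over $H'$ gives isomorphisms
$$E_0^{H''}\longrightarrow E^{H'},\qquad F_0^{H''}\longrightarrow F^{H'}.$$
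They commute with $\phi$. Hence every element of $K^{H'}$ is the average of an element $k_0\in K\cap E_0$.

We may regard $k_0$ as a combination of perfect matchings of the subgraph induced on $\{1,\dots,4q\}$. There it is orthogonal to every $X_P$ with $|P|\le t$. Apply Lemma \ref{short} to this subgraph and the partition $(2q-t,1^t)$. It expresses $k_0$ as a combination of vectors $M\ast Y$, where $M$ has range in $\{1,\dots,2q\}$ and $Y$ is conjugate to $Y_\mu$ for some $\mu\vdash2q$ with $\mu_1=2q-t-1$.

Lengthen the first row of $\mu$ to $n-t-1$. This gives a member of $\Lambda$ and leaves the columns of length at least two unchanged, so $Y\in\Y$. Also $M\in\B_{2q}$. Thus $k_0\in R$, and its average lies in $R$ as well.
\end{proof}

Now let $k\in V_\lam^\perp\cap\Q\B_{8t}$. By Lemma \ref{short} we can write $k=\sum_ic_i\,M_i\ast Y_i$ with $M_i\in\Omega$ and $Y_i\in\Y$. Put
$$k'=\sum_ic_i\,\rho(M_i)\ast Y_i .$$
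Since $\rho(M_i)\in\Z\B_{8t}$, we have $k'\in R\cap\Q\B_{16t}$. Since $M_i-\rho(M_i)$ lies in the $G$-stable space $W^\perp$, we have $k-k'\in W^\perp\cap\Q\B_q$. Lemma \ref{fi} gives $k-k'\in R$, and so $k\in R$. This proves Lemma \ref{local}.\qed

\end{document}
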